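# Equidistribution of Reed–Solomon Codes and Wiretap Protocols for Adaptive Intruders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Reed–Solomon code over a prime field, of any constant rate and with any evaluation points, meets every product of dense sets in the expected number of codewords. For dimension $k$ and sets of density at least $\gamma$, the largest relative error is $(\frac{\sin\pi\gamma}{\pi\gamma}+o(1))^k$. As a consequence, the coset code of Ozarow and Wyner stays private, at essentially optimal rate, against an intruder who reads symbols and also obtains linearly many arbitrary Boolean functions of individual symbols, all chosen adaptively. The same holds for Shamir's secret sharing. It also follows that, over prime fields, every long enough instance of optimal polynomial intersection with constant rate and constant list density is perfectly satisfiable. This answers a question of Sun and Wootters for prime fields. The main tool is an inverse theorem showing that polynomial phases are the only source of correlation along these codes.

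## I. Introduction

Alice sends Bob a message encoded as $n$ symbols, and each symbol travels through its own device. An intruder has broken into some devices and sees their symbols. From the others he can draw a few bits of his choice, and he may select each measurement after seeing the earlier outcomes. How much rate must Alice give up to keep the message private?

If the intruder only reads whole symbols, this is the wiretap II problem of Ozarow and Wyner [1]. Sending a random element of a coset of a Reed–Solomon code then achieves the optimal rate $1-\delta$ against a $\delta$ fraction of exposed symbols. Cheraghchi, Didier and Shokrollahi [2] explained this scheme through invertible extractors and considered stronger intruders. They observed that a guarantee for each individual observation gives security against adaptive intruders. They also handled arbitrary functions of the whole encoding, at the price of a side channel. We study arbitrary functions of individual symbols, with no side channel and no change to the code.

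An observation of such an intruder confines the encoding to a *box* $A_1\times\cdots\times A_n$. The underlying question is therefore whether a Reed–Solomon code has the right number of points in every large box. Two lines of work have approached it.

Benhamouda, Degwekar, Ishai and Rabin [3] studied Shamir's scheme when each share leaks a bit through a function fixed in advance. They proved security over prime fields at high rates and conjectured it at every constant rate. After several improvements, including [4], Nguyen [5] and Sun and Wootters [6] reached rates just below $1/2$, and Zhang, Wang and Kong [7] reached $0.489$. This notion of security averages over the $2^n$ boxes of a fixed grid, so it does not by itself control any particular box. For *random* linear codes, discrepancy bounds and leakage resilience were obtained by Doron et al. [8].

The *optimal polynomial intersection* problem asks for a codeword that lies in as many of the sets $A_i$ as possible. It is the main application of decoded quantum interferometry [9]. Sun and Wootters [10] asked for its worst-case optimum. For sets of density $1/2$, they showed that a $1-o(1)$ fraction of the constraints can be met at rates at least $0.7496$; see [6] for later progress. We know of no earlier result of this kind over prime fields at small constant rates.

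### A. Overview of our Results

Write $\mu(A)=|A|/p$ for $A\subseteq\mathbb F_p$, and put $\kappa(\gamma)=\frac{\sin\pi\gamma}{\pi\gamma}$. Note that $0<\kappa(\gamma)<1$ for $0<\gamma<1$.

**Theorem 1.** *Let $\alpha,\gamma\in(0,1)$ and $0<\epsilon<\kappa(\gamma)$, and let $n\ge n_0(\alpha,\gamma,\epsilon)$. Let $p$ be any prime, let $x_1,\dots,x_n\in\mathbb F_p$ be distinct, and let $P$ be a uniformly random polynomial of degree less than $k$, where $\alpha n\le k\le n$. Then all sets $A_i\subseteq\mathbb F_p$ with $\mu(A_i)\ge\gamma$ satisfy*
$$\left|\frac{\Pr[P(x_i)\in A_i\text{ for all }i]}{\prod_i\mu(A_i)}-1\right|\le(\kappa(\gamma)+\epsilon)^k .$$
*If $k<n$, some such sets make the left side at least $(\kappa(\gamma)-\epsilon)^k$.*

In Section VI we prove this theorem and deduce a wiretap protocol of rate arbitrarily close to $1-\delta$ in the adaptive model of Section III. Section VII gives the applications to polynomial intersection and secret sharing.

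Ordinary Fourier analysis is not enough below rate $1/2$, since the symbols then satisfy quadratic and higher relations. Section IV shows that polynomial relations are scarce, even if they are only required to hold with exponentially small bias. Here we use the recent list recovery theorem for Reed–Solomon codes [11], [12]. List recovery of the dual code also appears in the recent work on leakage; see [7].

Section V shows that nothing else causes correlation. A general inverse theorem for Gowers norms would bring in nilsequences, for which the counting of Section IV is unavailable. We begin as Gowers [13] does, by differencing and finding approximate groups. We then run a random walk on all coordinates at once. The scarcity of relations caps its entropy, and this forces one of the approximate groups to be close to a true subgroup. That subgroup yields a polynomial phase. The entropy step uses the fibring inequality familiar from the work of Green, Manners and Tao [14].

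## II. Preliminaries and Basic Facts

### A. Notation

Logarithms are natural, $H$ is Shannon entropy, and $\mathrm{dist}$ is statistical distance. We write $e(t)=\exp(2\pi it/p)$ and $\langle f,g\rangle=\mathbb E_xf(x)\overline{g(x)}$. The space of polynomials of degree less than $k$ is $\mathcal P_k$. An expectation over $P$ is over $\mathcal P_k$.

From Section IV on, $k$ is large, $p\ge k$ is prime, and $x_1,\dots,x_N$ are $N=O(k)$ distinct points. Constants and $o(\cdot)$ terms may depend on the parameters declared fixed. They never depend on $p$, the points, or the sets and functions involved. In particular, $k/\log p=o(k)$.

### B. Two Known Theorems

**Theorem 2** (Brakensiek et al. [11]; in this form, Jeronimo [12]). *Fix $\alpha\in(0,1)$ and $\ell$. Let $x_1,\dots,x_N$ be distinct elements of a prime field, and let $L_1,\dots,L_N$ be sets of size at most $\ell$. For large $N$, at most $N^{O(1)}$ polynomials $F$ of degree at most $(1-\alpha)N$ satisfy $F(x_i)\in L_i$ for all $i$.*

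The Appendix contains a proof. We use the theorem in dual form. The vectors $a$ with $\sum_ia_iQ(x_i)=0$ for all $Q\in\mathcal P_m$ are the vectors $(\lambda_iF(x_i))_i$ with $\deg F<N-m$, for fixed nonzero $\lambda_i$. So if $m=\Omega(N)$, a box with sides of bounded size contains $N^{O(1)}$ of them.

The next statement is the noncommutative Balog–Szemerédi–Gowers theorem.

**Theorem 3** (Tao [15, Section 5]). *For every $c>0$ there is $C$ with the following property. Let $R$ be a finite subset of a group in which $g_1^{-1}g_2=g_3^{-1}g_4$ has at least $c|R|^3$ solutions. Then some $Z\subseteq R$ satisfies $|Z|\ge|R|/C$ and $|(Z^{-1}Z)^M|\le C^M|R|$ for all $M\ge1$.*

Indeed, [15] gives an approximate group of size $O(|R|)$ with a translate containing $\Omega(|R|)$ elements of $R$, and we take $Z$ to be these elements.

### C. Polynomial Phases

Fix $d\ge0$. Let $\Phi_d$ be the additive group of polynomials of degree at most $d$ modulo constants, represented with constant term zero. For $f\colon\mathbb F_p\to\mathbb C$, put
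$$\hat f(\psi)=\langle f,e(\psi)\rangle,\qquad \|f\|_d=\max_{\psi\in\Phi_d}|\hat f(\psi)| .$$
Weil's bound gives $|\mathbb E_x e(\psi(x))|\le d/\sqrt p$ for $\psi\neq0$ and $p>d$.

Suppose $|f|\le1$ and $s$ phases have $|\hat f(\psi)|\ge\eta$. Cauchy–Schwarz gives $s^2\eta^2\le s+s^2d/\sqrt p$. Hence, for large $p$,
$$|\{\psi\in\Phi_d:|\hat f(\psi)|\ge\eta\}|\le2/\eta^2. \tag{1}$$

**Lemma 4.** *For all $d$ and $\eta>0$ there is $\ell$ such that the following holds for large $p$. Every $f$ with $|f|\le1$ can be written as $f=u+v$, where $|u|,|v|\le3$, $\|v\|_d\le\eta$, and*
$$u=\sum_{\psi\in L}a(\psi)e(\psi),\qquad 0\in L\subseteq\Phi_d,\quad |L|\le\ell,\quad|a(\psi)|\le|\hat f(\psi)|.$$

*Proof.* Let $\psi_1,\dots,\psi_s$ be the phases with $|\hat f|\ge\eta/2$, so that $s\le8/\eta^2$. The set $F_r=\{\sum t_j\psi_j:t_j\in\mathbb Z,\ |t_j|\le r\}$ has size at most $(2r+1)^s$. So some bounded $r$ has $|F_{r+1}|\le(1+\eta/2)|F_r|$.

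Put $F=F_r$, $L=F-F$ and $w(\psi)=|F\cap(F+\psi)|/|F|$. Then $0\le w\le1$ and $w(\psi_j)\ge1-\eta/2$. The kernel
$$\mathcal K(x,y)=\frac1{|F|}\Big|\sum_{\psi\in F}e(\psi(x)-\psi(y))\Big|^2=\sum_{\psi\in L}w(\psi)e(\psi(x)-\psi(y))$$
is nonnegative, and $\mathbb E_y\mathcal K(x,y)=1+o(1)$ by Weil's bound.

Let $u(x)=\mathbb E_y\mathcal K(x,y)f(y)$. Then $|u|\le1+o(1)$ and $a(\psi)=w(\psi)\hat f(\psi)$. Weil's bound also gives $\hat v(\psi)=(1-w(\psi))\hat f(\psi)+o(1)$, which has modulus at most $\eta/2+o(1)$. ∎

## III. The Formal Model

**Definition 5.** A *$(t,b)$-intruder* is a computationally unbounded algorithm that adaptively queries a string $Y\in\mathbb F_p^n$. It may make up to $t$ *read queries*, each returning a symbol $Y_i$. It may also make up to $b$ *bit queries*, each returning $g(Y_i)$ for a position $i$ and a function $g\colon\mathbb F_p\to\{0,1\}$ of its choice. The queries may be interleaved in any order, and positions may be revisited. Its *view* consists of its coins and the answers.

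The *coset protocol* of dimension $k$ is that of [1]. The decoder is a linear map $D\colon\mathbb F_p^n\to\mathbb F_p^{n-k}$ whose kernel is the code $\{(P(x_i))_i:P\in\mathcal P_k\}$. The encoder sends a uniformly random preimage of the message. Both run in polynomial time, decoding never fails, and the rate is $1-k/n$.

Theorem 1 applies equally to strings $(v_iP(x_i)+w_i)_i$ with $v_i\ne0$, because the affine maps can be absorbed into the sets. In particular it applies to every coset of the code. In the language of [2], it says that $D$ is an invertible extractor for uniform distributions on dense boxes, with exponentially small *relative* error at every output.

## IV. Polynomial Relations Among Code Symbols

Fix $d$. Throughout this section $I\subseteq[N]$ is a set of discarded positions with $|I|\le k/(4\cdot d!)$, and $V_I=\prod_{i\in I}(X-x_i)$. To a tuple $\psi=(\psi_i)_{i\notin I}$ of elements of $\Phi_d$ we associate the function
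$$\Psi(P)=\sum_{i\notin I}\psi_i(P(x_i))=\sum_{j=1}^d\Lambda_j(P^j),\qquad\Lambda_j(F)=\sum_{i\notin I}a_{ij}F(x_i),$$
where $a_{ij}$ is the coefficient of degree $j$ in $\psi_i$.

**Definition 6.** The tuple $\psi$ is *$(I,C)$-biased* if $|\mathbb E\,e(\Psi(P))|\ge C^{-k}$ after conditioning on some values of $(P(x_i))_{i\in I}$.

It is *$(I,C)$-periodic* if there is a nonzero polynomial $S$ with $p^{\deg S}\le C^k$ such that $\Psi(P+R)=\Psi(P)$ whenever $P\in\mathcal P_k$ and $R$ is a multiple of $V_I^{d!}S$ of degree less than $k/2$.

Two facts are immediate.

- A biased tuple stays biased when $I$ is enlarged, by further conditioning.
- Periodicity is preserved by negation and by the translation $\psi_i(x)\mapsto\psi_i(x+h(x_i))$ for $h\in\mathcal P_k$. The sum of an $(I,C)$-periodic tuple and an $(I,C')$-periodic tuple is $(I,CC')$-periodic.

### A. Bias Implies Periodicity

**Lemma 7.** *Let $\Lambda$ be a linear functional on $\mathbb F_p[X]$, and let $j\ge1$, $\rho\ge0$ and $m\ge4j^2(\rho+1)$ be integers. Suppose that*
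$$\mathbb E_{P_1,\dots,P_j\in\mathcal P_m}\,e(\Lambda(P_1\cdots P_j))>(j-1)p^{-\rho-1}.$$
*Then there is a nonzero $S$ of degree at most $2j^2\rho$ such that $\Lambda$ vanishes on all multiples of $S$ of degree less than $jm-j(\rho+1)$.*

*Proof.* Single out any one argument. The expectation is the probability, over the others, that the resulting linear form is zero. Hence it does not decrease when an argument is restricted to a subspace.

Let $0\le s\le(j-1)(m-\rho-1)$, and write $s=s_1+\dots+s_{j-1}$ with $0\le s_t\le m-\rho-1$. Restrict $P_t$ to $X^{s_t}\mathcal P_{\rho+1}$ for each $t<j$. One of these arguments is zero with probability at most $(j-1)p^{-\rho-1}$. So some nonzero choice makes the form in $P_j$ vanish. This gives a nonzero $S_s$ of degree at most $(j-1)\rho$ with
$$\Lambda(S_sX^u)=0\qquad(s\le u<s+m).$$

Choose at most $2j$ values of $s$, including both endpoints of its range, with gaps at most $m/2$. Let $S$ be the product of the corresponding $S_s$, so that $\deg S\le2j^2\rho\le m/2$. For each chosen $s$ we have $\Lambda(SX^u)=0$ when $s\le u<s+m-\deg S$. These intervals cover all $u<(j-1)(m-\rho-1)+m-\deg S$, which suffices. ∎

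**Lemma 8.** *For every $C\ge1$ there is $C'$ such that, for large $k$, every $(I,C)$-biased tuple is $(I,C')$-periodic.*

*Proof.* We may assume $d\ge1$. Put $\beta=C^{-2^dk}$ and $\rho=\lfloor\log(d/\beta)/\log p\rfloor$. Then $\beta>dp^{-\rho-1}$ and $\rho\log p=O(k)$.

For $j=d,\dots,0$ we construct a polynomial $T_j$ and an integer $k_j$, starting from $T_d=V_I$ and $k_d=k$. Let $U_j$ be the space of multiples of $T_j$ of degree less than $k_j$. The spaces will shrink as $j$ decreases. We maintain the property that, for all $j'>j$, the function $\Lambda_{j'}(P^{j'})$ on $\mathcal P_k$ is invariant under adding elements of $U_j$.

Suppose $T_j$ and $k_j$ are given, with $j\ge1$. By averaging, $e(\Psi)$ has mean of modulus at least $C^{-k}$ on some coset of $U_j$. On that coset the terms of degree above $j$ are constant. Applying Cauchy–Schwarz $j$ times gives
$$\mathbb E_{R_1,\dots,R_j\in U_j}\,e(j!\,\Lambda_j(R_1\cdots R_j))\ge\beta .$$
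Apply Lemma 7 to $F\mapsto j!\,\Lambda_j(T_j^jF)$ with $m=k_j-\deg T_j$, and call the resulting polynomial $S_j$. Set
$$T_{j-1}=T_j^jS_j,\qquad k_{j-1}=k-j(k-k_j)-j(\rho+1).$$
Then $\Lambda_j$ vanishes on the multiples of $T_{j-1}$ of degree less than $k_{j-1}+(j-1)k$. For $P\in\mathcal P_k$ and $R\in U_{j-1}$, the polynomial $(P+R)^j-P^j$ is such a multiple. This maintains the property.

Throughout, $k_j=k-o(k)$ and $\deg T_j\le k/4+o(k)$, so $m$ is large enough for Lemma 7. At the end $T_0=V_I^{d!}S$ with $\deg S=O(\rho)$, as required. ∎

### B. Counting Periodic Tuples

For a fixed $S$, Theorem 2 bounds the number of periodic tuples in a box. There may, however, be exponentially many choices of $S$. We handle this by adding independent samples: the entropy of their sum grows slowly, while their poles seldom cancel.

**Lemma 9.** *Fix $C$ and $\ell$, and let $L_i\subseteq\Phi_d$ have size at most $\ell$. Then $\prod_{i\notin I}L_i$ contains at most $\exp(o(k))$ tuples that are $(I,C)$-periodic.*

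*Proof.* Let $R$ be as in Definition 6. Then $\Psi(s(1+tR))=\Psi(s)$ for all $s,t\in\mathbb F_p$. Comparing coefficients of $s^jt$ gives $\Lambda_j(R)=0$ for each $j$.

Put $m=\lfloor k/5\rfloor$ and $\rho=\lfloor k\log C/\log p\rfloor=o(k)$. We treat each $j$ separately and absorb the nonzero factors $V_I(x_i)^{d!}$ into the coefficients. It then suffices to bound the size of a set $\mathcal A$ of vectors with two properties. Each coordinate takes at most $\ell$ values, and each $a\in\mathcal A$ has a nonzero $S$ of degree at most $\rho$ with
$$\sum_ia_iS(x_i)Q(x_i)=0\qquad(Q\in\mathcal P_m). \tag{2}$$

Let $F_a=\sum_ia_i/(X-x_i)$. For any polynomial $S$, expansion at infinity gives
$$SF_a=(\text{a polynomial})+\sum_{u\ge0}X^{-u-1}\sum_ia_iS(x_i)x_i^u. \tag{3}$$
By (2), we can fix a rational function $r_a$ with $F_a=r_a+O(X^{-m-1})$ whose reduced monic denominator $D_a$ has degree at most $\rho$. A nonzero rational function with denominator of degree at most $m$ is not $O(X^{-m-1})$. Therefore, when $2M\rho\le m$, the sum $a^1+\dots+a^M$ of elements of $\mathcal A$ determines $r_{a^1}+\dots+r_{a^M}$.

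Let $a$ be uniform in $\mathcal A$, and fix $M$ and $\tau>0$. We first remove the frequent poles. For each monic irreducible $\pi$, let $t_\pi\ge0$ be least with $\Pr[\pi^{t_\pi+1}\text{ divides }D_a]\le\tau$. By Markov's inequality, $D_0=\prod\pi^{t_\pi}$ has degree at most $\rho/\tau$. Let $D'=D_a/\gcd(D_a,D_0)$, the denominator of $D_0r_a$. Each $\pi$ divides $D'$ with probability at most $\tau$.

Take independent copies $a^1,\dots,a^M$, with denominators $D'_1,\dots,D'_M$. Write $D'_j=G_jG'_j$, where $G'_j$ collects the full powers of those irreducibles that divide another $D'_{j'}$.

The factor $G_j$ divides the denominator of $D_0\sum_tr_{a^t}$. Given $\sum_ta^t$, it therefore has at most $2^{M\rho}$ possible values. The factor $G'_j$ has expected degree at most $M\tau\rho$, so
$$H(G'_j)\le\log(\rho+1)+M\tau k\log C.$$
Each coordinate of $\sum_ta^t$ takes at most $(M+1)^\ell$ values. Altogether,
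$$M\,H(D')\le N\ell\log(M+1)+M^2\tau k\log C+o(k).$$
Given $\epsilon>0$, choose $M$ large and then $\tau$ small. We obtain $H(D')\le\epsilon k$ for large $k$.

Finally, fix $D'$. The polynomial $S^*=D_0D'$ is a multiple of $D_a$ of degree $o(k)$. By (3), the vector $(a_iS^*(x_i))_i$ is orthogonal to the evaluations of $\mathcal P_{m-\deg S^*}$. By Theorem 2 it has $k^{O(1)}$ possible values, and each comes from at most $\ell^{\deg S^*}$ vectors $a$. Thus $\log|\mathcal A|\le\epsilon k+o(k)$, and $\epsilon$ was arbitrary. ∎

## V. An Inverse Theorem for Reed–Solomon Codes

**Theorem 10.** *For every integer $d\ge0$ and all $K>1$ and $\delta>0$, there is $\eta>0$ such that the following holds for large $k$. Let $N\le k+d\lceil k/2\rceil$, and let $f_1,\dots,f_N\colon\mathbb F_p\to\mathbb C$ be bounded by $1$. If at least $\delta k$ of them satisfy $\|f_i\|_d\le\eta$, then*
$$\Big|\mathbb E_P\prod_{i}f_i(P(x_i))\Big|<K^{-k}.$$

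### A. Two Lemmas

**Lemma 11.** *Assume Theorem 10 for a given $d$. For $K>1$ and $0<\theta\le1/(4\cdot d!)$ there are $C$ and $\eta'>0$ such that the following holds for large $k$. Suppose $N\le k+d\lceil k/2\rceil$, $|f_i|\le1$, and $|\mathbb E_P\prod_if_i(P(x_i))|\ge K^{-k}$. Then there are a set $I$ of size at most $\theta k$ and an $(I,C)$-biased tuple $\psi$ with $|\hat f_i(\psi_i)|\ge\eta'$ for all $i\notin I$.*

*Proof.* Write $f_i=u_i+v_i$ by Lemma 4 and expand the product into $2^N$ terms. If the parameter of that lemma is small enough, Theorem 10 shows that the terms with more than $\theta k/2$ factors $v_i$ contribute at most $K^{-k}/2$ in total.

Expand each $u_i$ into its boundedly many phases. For some set $I$ with $|I|\le\theta k/2$, some tuple $\psi$ and some constant $C$, we get
$$\prod_{i\notin I}|\hat f_i(\psi_i)|\cdot\Big|\mathbb E_P\,e(\Psi(P))\prod_{i\in I}\frac{v_i(P(x_i))}{3}\Big|\ge C^{-k}.$$
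All factors are at most $1$. So $\psi$ is $(I,C)$-biased, and at most $\theta k/2$ indices have $|\hat f_i(\psi_i)|<\eta':=C^{-2/\theta}$. Add these indices to $I$. ∎

The second lemma is a standard kind of statement: a distribution whose entropy barely grows under convolution is close to a coset (compare [14]). We prove it for groups that need not be abelian.

**Lemma 12.** *Let $\nu,\nu'$ be distributions on a finite group. Suppose $H(\nu*\nu')$ exceeds each of $H(\nu)$ and $H(\nu')$ by at most $10^{-6}$. Then there are $g_0\in\operatorname{supp}\nu$ and a subgroup $\Gamma$ such that $\sigma=g_0^{-1}\nu$ satisfies*
$$\sigma(\Gamma)\ge0.9,\qquad|\Gamma\cap\operatorname{supp}\sigma|\ge0.7|\Gamma|.$$

*Proof.* Let $\lambda=\nu*\nu'$ and $s=10^{-3}$. The two entropy differences are average relative entropies, so Pinsker's inequality gives
$$\mathbb E_{g\sim\nu}\,\mathrm{dist}(g\nu',\lambda)\le s,\qquad\mathbb E_{g\sim\nu'}\,\mathrm{dist}(\nu g,\lambda)\le s.$$
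Choose $g_0\in\operatorname{supp}\nu$ and $g_1$ such that $g_0\nu'$ and $\nu g_1$ are within $s$ of $\lambda$. Then $\mathrm{dist}(\sigma g_1,\nu')\le2s$ and $\mathbb E_{g\sim\sigma}\mathrm{dist}(g\nu',\nu')\le2s$. Hence $\mathbb E_{g\sim\sigma}\mathrm{dist}(g\sigma,\sigma)\le6s$.

The sets $\Sigma_t=\{g:\mathrm{dist}(g\sigma,\sigma)\le t\}$ are symmetric and satisfy $\Sigma_t\Sigma_{t'}\subseteq\Sigma_{t+t'}$. By Markov's inequality, $\sigma(\Sigma_{0.1})\ge0.9$. If $g\in\Sigma_{0.4}$, then $\sigma(g\Sigma_{0.1})\ge0.5$. So $g\Sigma_{0.1}$ meets $\Sigma_{0.1}$, and $g\in\Sigma_{0.2}$. It follows that $\Gamma=\Sigma_{0.2}$ is a subgroup.

The average of $g\sigma$ over $g\in\Gamma$ is within $0.2$ of $\sigma$ and is constant on $\Gamma$. It gives mass at least $0.7$ to $\Gamma\cap\operatorname{supp}\sigma$, which proves the last claim. ∎

### B. Proof of Theorem 10

If $N\le k$, the symbols are independent and the expectation has modulus at most $\eta^{\delta k}$. This includes the case $d=0$. We assume the theorem for $d$ and prove it for $d+1$ with $N>k$. We may take $\delta\le1/10$.

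Suppose the expectation has modulus at least $K^{-k}$, and let $J$ be any set of $\lceil\delta k\rceil$ positions. We show that some $i\in J$ has $\|f_i\|_{d+1}=\Omega(1)$. All constants below depend only on $d,K,\delta$, unless a subscript indicates otherwise.

*Step 1: Differencing.* Choose a set $B$ of $\lceil k/2\rceil$ positions disjoint from $J$. Let $\mathcal H\subseteq\mathcal P_k$ consist of the polynomials vanishing at these positions, and write $h_i=h(x_i)$. The dimension of $\mathcal H$ is $k'=\lfloor k/2\rfloor$. For uniform $h\in\mathcal H$, any $k'$ of the values $h_i$ with $i\notin B$ are independent and uniform. By Cauchy–Schwarz,
$$K^{-2k}\le\mathbb E_{h\in\mathcal H}\Big|\mathbb E_P\prod_{i\notin B}f_i(P(x_i)+h_i)\overline{f_i(P(x_i))}\Big| .$$
So the inner quantity is at least $K^{-2k}/2$ for at least a $K^{-2k}/2$ fraction of $h$.

We now delete the positions in $B$. Put $\theta=\min\{\delta/2,\,1/(4\cdot d!)\}$. For each such $h$, Lemma 11 gives a set $I_h$ of size at most $\theta k/2$ and an $(I_h,O(1))$-biased tuple $\psi^h$ with
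$$\big|\mathbb E_xf_i(x+h_i)\overline{f_i(x)}\,e(-\psi^h_i(x))\big|\ge\eta'\qquad(i\notin I_h). \tag{4}$$

*Step 2: Approximate groups.* Let $G=\mathbb F_p\times\Phi_d$ with the product
$$(y,\psi)(y',\psi')=\big(y+y',\ \psi(x)+\psi'(x+y)\big).$$
This is a group of order $p^{d+1}$. We say that $(y,\psi)$ lies *over* $y$. The unitary operators $T_{(y,\psi)}f(x)=e(-\psi(x))f(x+y)$ satisfy $T_gT_{g'}=T_{gg'}$ up to a scalar of modulus one. Define
$$R_i(\xi)=\{g\in G:|\langle T_gf_i,f_i\rangle|\ge\xi\}.$$
By (1), this set has at most $2/\xi^2$ elements over each $y$. Inequality (4) says that $(h_i,\psi_i^h)\in R_i(\eta')$.

Fix $\tau>0$, and let $R\subseteq R_i(\eta')$ have size at least $\tau p$. Summing the vectors $T_gf_i$ with suitable phases and applying Cauchy–Schwarz gives
$$\sum_{g,g'\in R}|\langle T_{g^{-1}g'}f_i,f_i\rangle|\ge\eta'^2|R|^2 .$$
Thus $\Omega(p^2)$ pairs have $g^{-1}g'$ in $R_i(\eta'^2/2)$, a set of size $O(p)$. By Cauchy–Schwarz again, $R$ satisfies the hypothesis of Theorem 3.

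Applying that theorem repeatedly, we partition $R_i(\eta')$ into a remainder of size less than $\tau p$ and $O(1)$ *pieces* $Z$, each with
$$|Z|=\Omega(p),\qquad|(Z^{-1}Z)^M|=O_M(p). \tag{5}$$
Moreover, $(Z^{-1}Z)^M$ has $O_M(1)$ elements over each $y$. To see this, note that $Z^{-1}Z$ has elements over $\Omega(p)$ points. Multiplying it by a fibre of size $s$ produces $\Omega(sp)$ elements of $(Z^{-1}Z)^{M+1}$.

The fraction of $h\in\mathcal H$ for which more than $\theta k/2$ of the $h_i$ lie under the respective remainders is at most $2^N\tau^{\theta k/2}$. Choose $\tau$ to make this less than $K^{-2k}/4$, and discard those $h$. For the others, add the offending positions to $I_h$. Now $|I_h|\le\theta k$, and $\psi^h$ is $(I_h,O(1))$-periodic by Lemma 8.

By the pigeonhole principle there are a set $I$, pieces $Z_i$, a constant $C$, and a set $\mathcal H_1\subseteq\mathcal H$ of density at least $C^{-k}$ such that all $h\in\mathcal H_1$ satisfy
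$$I_h=I,\qquad(h_i,\psi^h_i)\in Z_i\quad(i\notin I).$$

*Step 3: A random walk with capped entropy.* The pairs $(h,(\psi_i)_{i\notin I})$ with $h\in\mathcal H$ form a group under the coordinatewise version of the product above. For each $i$, the map to $(h_i,\psi_i)$ is a homomorphism to $G$.

Write $g(h)=(h,\psi^h)$ and fix $h^0\in\mathcal H_1$. Let $X^{(t)}$ be the product of $2^t$ independent copies of $g(h^0)^{-1}g(h)$, where $h$ is uniform in $\mathcal H_1$. The $\mathcal H$-component of $X^{(t)}$ has entropy at least $k'\log p-k\log C$.

Let $t$ be bounded. By the closure properties following Definition 6, the tuple of phases in $X^{(t)}$ is $(I,O_t(1))$-periodic. The $i$th coordinate of $X^{(t)}$ lies in $(Z_i^{-1}Z_i)^{2^t}$. So, given the $\mathcal H$-component, each phase lies in a list of size $O_t(1)$. Lemma 9 now yields
$$k'\log p-k\log C\le H(X^{(t)})\le k'\log p+o(k).$$
The constant $C$ does not depend on $t$. Put $\epsilon=10^{-6}\delta/16$. There is therefore a bounded $t$ such that $X=X^{(t)}$ and an independent copy $X'$ satisfy
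$$H(XX')-H(X)\le\epsilon k. \tag{6}$$

*Step 4: Finding a subgroup.* Number the positions of $J\setminus I$ as $1,\dots,r$, where $\delta k/2\le r\le k'$. Let $X_i\in G$ be the $i$th coordinate of $X$. The chain rule, followed by further conditioning, gives
$$H(XX')\ge\sum_{i=1}^rH(X_iX_i'\mid X_{<i},X'_{<i})+H(X\mid X_{\le r}).$$
By (6), the nonnegative numbers
$$\Delta_i=H(X_iX'_i\mid X_{<i},X'_{<i})-H(X_i\mid X_{<i})$$
sum to at most $\epsilon k$. At least half of them are at most $4\epsilon/\delta$.

Evaluation at these $r$ positions maps $\mathcal H$ onto $\mathbb F_p^r$. Hence $\sum_iH(X_i\mid X_{<i})\ge r\log p-k\log C$. By (5), each $X_i$ takes $O(p)$ values. So all but $o(k)$ of the summands are at least $0.9\log p$. Fix an $i$ with this property and with $\Delta_i\le4\epsilon/\delta$.

Let $\nu,\nu'$ be the laws of $X_i$ conditioned on two independent samples of $X_{<i}$. With probability at least $3/4$ we have $H(\nu)\ge\frac12\log p$. The nonnegative quantity $2H(\nu*\nu')-H(\nu)-H(\nu')$ has mean $2\Delta_i$, so it is at most $10^{-6}$ with probability at least $1/2$. Choose samples with both properties, and take $\Gamma$ and $\sigma$ from Lemma 12.

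Put $A=Z_i^{-1}Z_i$ and $M=2^{t+1}$. Then $\operatorname{supp}\sigma\subseteq A^M$, so $|\Gamma|=O(p)$. If $\Gamma$ were trivial, we would have $H(\nu)\le0.1\log p+O(1)$. Since $G$ is a $p$-group, it follows that $|\Gamma|=p$ and $|A^M\cap\Gamma|\ge0.7p$.

Each left coset of $\Gamma$ that meets $Z_i$ contributes at least $0.7p$ elements to $Z_iA^M$. That set has size at most $|A^{M+1}|=O(p)$. So $Z_i$ meets $O(1)$ cosets, and some coset $g\Gamma$ contains $\Omega(p)$ elements of $Z_i$.

*Step 5: Recovering a phase.* Since $Z_i$ has $O(1)$ elements over each point, $\Gamma$ is not contained in $\{0\}\times\Phi_d$. It is therefore generated by an element $(1,\psi)$. Choose $\phi$ of degree at most $d+1$ with $\psi(x)=\phi(x+1)-\phi(x)$. Then
$$\Gamma=\{\gamma_y=(y,\ \phi(x+y)-\phi(x)):y\in\mathbb F_p\}.$$
Put $F=e(-\phi)f_i$ and $F'=e(-\phi)T_g^*f_i$. For $\Omega(p)$ values of $y$,
$$\big|\mathbb E_xF(x+y)\overline{F'(x)}\big|=|\langle T_{g\gamma_y}f_i,f_i\rangle|\ge\eta'.$$
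Parseval's identity gives $\sum_{\chi\in\Phi_1}|\hat F(\chi)|^2|\hat F'(\chi)|^2=\Omega(1)$. As $|F'|\le1$, some linear $\chi$ has $|\hat F(\chi)|=\Omega(1)$. Thus $f_i$ correlates with $e(\phi+\chi)$, and $\|f_i\|_{d+1}=\Omega(1)$. ∎

## VI. Equidistribution and Asymptotically Optimal Wiretap Protocols

### A. Proof of Theorem 1

Write $\kappa=\kappa(\gamma)$, and assume without loss of generality that $\kappa+\epsilon<1$. Put $d=\lceil2/\alpha\rceil$, so that Theorem 10 applies with $N=n$. Let $f_i=\mathbf 1_{A_i}/\mu(A_i)-1$. These functions have mean zero, and any $k$ symbols are independent. The quantity to be bounded is therefore
$$\mathcal E=\sum_{T\subseteq[n],\,|T|>k}\mathbb E_P\prod_{i\in T}f_i(P(x_i)).$$

We first bound the coefficients of $f_i$. Let $\psi\in\Phi_d$ be nonzero. By Weil's bound, $\psi(x)/p$ is equidistributed modulo $1$ as $p\to\infty$, uniformly in $\psi$. For a set $A$ of density $\mu$ and any angle $\omega$,
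$$\mathbb E\,\mathbf 1_A\cos\Big(\frac{2\pi\psi}p-\omega\Big)\le\mu\cos\pi\mu+\mathbb E\Big(\cos\Big(\frac{2\pi\psi}p-\omega\Big)-\cos\pi\mu\Big)_+=\frac{\sin\pi\mu}\pi+o(1).$$
Since $\kappa(\cdot)$ is decreasing, $|\hat f_i(\psi)|\le\kappa+o(1)$.

Fix a small $\delta\le1/(4\cdot d!)$. Apply Lemma 4 to $\gamma f_i$ and rescale. This gives $f_i=u_i+v_i$ with $|u_i|,|v_i|\le3/\gamma$, and lists $L_i$. The zero phase has coefficient zero in $u_i$. Expand $\mathcal E$ according to the set $I\subseteq T$ of positions where $v_i$ is chosen.

There are at most $3^n$ terms with $|I|>\delta k$. By Theorem 10, a small enough parameter in Lemma 4 makes their total at most $\kappa^k$ in modulus. This choice fixes the list size $\ell$.

Now fix $I$ with $|I|\le\delta k$, and condition on the symbols in $I$. We have
$$\sum_{T\supseteq I,\,|T|>k}\ \prod_{i\in T\setminus I}u_i(P(x_i))=\sum_\psi a(\psi)\,e(\Psi(P)).$$
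Here $\psi$ ranges over the tuples in $\prod_{i\notin I}L_i$ with more than $k-|I|$ nonzero entries, and $a(\psi)$ is the product of the coefficients of those entries. Hence $|a(\psi)|\le(\kappa+o(1))^{(1-\delta)k}$.

Take $C=\ell^{1/\alpha}$. By Lemmas 8 and 9, at most $\exp(o(k))$ tuples are $(I,C)$-biased. For the remaining tuples, the moduli of the conditional means of $e(\Psi)$ sum to at most $\ell^nC^{-k}\le1$. Therefore
$$|\mathcal E|\le\kappa^k+\sum_{j\le\delta k}\binom nj\,(3/\gamma)^{\delta k}\exp(o(k))\,(\kappa+o(1))^{(1-\delta)k}.$$
For small $\delta$ and large $n$, this is at most $(\kappa+\epsilon)^k$.

For the lower bound, choose nonzero $\lambda_i$ with $\sum_{i\le k+1}\lambda_iP(x_i)=0$ on $\mathcal P_k$. Let $\lambda_iA_i$ be an interval of length $\lceil\gamma p\rceil$ for $i\le k+1$, and let the other sets be $\mathbb F_p$. Then $\mathcal E$ is the sum, over frequencies $t\neq0$, of the product of the normalized Fourier coefficients of these intervals at $t$. The term $t=1$ has modulus $(\kappa+o(1))^{k+1}$. Translating one interval by $s$ multiplies the $t$th term by $e(-ts)$. By Parseval's identity in $s$, some translate has $|\mathcal E|\ge(\kappa+o(1))^{k+1}$. ∎

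### B. The Wiretap Protocol

**Theorem 13.** *For all $\alpha,K>0$ there is $c>0$ such that the following holds for large $n$. Consider the coset protocol over any prime field, with any evaluation points and dimension $k\ge t+\alpha n$. For every $(t,Kn)$-intruder and every message, the view is within statistical distance $\exp(-cn)$ of the view on a uniformly random string.*

*Proof.* By convexity we may fix the intruder's coins. A possible view specifies the symbols on a set $T$ with $|T|\le t$ and confines each other symbol to a set $A_i$. On a uniform string its probability is $p^{-|T|}w$, where $w=\prod_{i\notin T}\mu(A_i)$.

Induction on the query tree shows that the sum of $p^{-|T|}$ over all views is at most $2^{Kn}$. So the views with $w<2^{-(K+1)n}$ have total probability at most $2^{-n}$ on a uniform string.

Consider any other view. At most $\alpha n/2$ positions outside $T$ have density below $\gamma=2^{-2(K+1)/\alpha}$. Together with $T$ they number at most $k-\alpha n/2$, so the encoding is uniform on them. Condition on their values. The remaining symbols have the form $v_iP(x_i)+w_i$, where $v_i\ne0$ and $P$ is uniform in $\mathcal P_{k''}$ for some $k''\ge\alpha n/2$.

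By Theorem 1, the view has probability $(1\pm\exp(-\Omega(n)))\,p^{-|T|}w$ under every message. These views carry all but $2^{-n}$ of the uniform measure, and the result follows. ∎

For $t=\delta n$, the rate is $1-\delta-\alpha$ up to rounding, and $\alpha$ is arbitrarily small. The upper bound $1-\delta+o(1)$ holds even without bit queries [1]. Hence linearly many bit queries cost no rate asymptotically.

**Remark 14.** Every view with $w\ge2^{-(K+1)n}$ changes the probability of every message by a factor of only $1\pm\exp(-\Omega(n))$, whatever the prior. If the intruder's queries produce only such views, the protocol has zero leakage in the sense of [2].

## VII. Further Applications and Extensions

### A. Optimal Polynomial Intersection

A relative error smaller than $1$ means that the box contains a codeword.

**Corollary 15.** *Fix $\alpha,\gamma\in(0,1)$ and let $n$ be large. For every prime $p$, all distinct $x_1,\dots,x_n\in\mathbb F_p$, and all sets $A_i$ of size at least $\gamma p$, some polynomial $P$ of degree less than $\alpha n$ satisfies $P(x_i)\in A_i$ for every $i$.*

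Thus the worst-case satisfaction ratio asked for in [10] is exactly $1$ over prime fields, at every constant rate and density. Theorem 1 also counts the solutions. It does not provide an efficient way to find one.

### B. Secret Sharing with Interactive Leakage

In Shamir's scheme with threshold $k$, the shares of a secret $s$ are $s+x_iP(x_i)$, where $P$ is uniform in $\mathcal P_{k-1}$ and $x_i\ne0$. The proof of Theorem 13 applies to these strings without change.

**Corollary 16.** *Fix $\alpha,K>0$, and suppose $k>t+\alpha n$. For Shamir's scheme over any prime field, the views of a $(t,Kn)$-intruder on any two secrets are within distance $\exp(-\Omega(n))$.*

In particular, shareholders who run any interactive protocol with $O(n)$ broadcast bits reveal essentially nothing about the secret to a listener. The conjecture of [3] is the special case of one non-adaptive bit per share.

### C. Limitations

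Some condition on the field is needed. In characteristic two, take a nonzero dual codeword $\lambda$ and prescribe the bits $\mathrm{Tr}(\lambda_iY_i)$ on its support so that their sum is odd. The resulting box has sides of density at least $1/2$ and contains no codeword.

The budget of $O(n)$ bits in Corollary 16 cannot be raised to $O(n\log n)$, since $\log_2k+O(1)$ bits per share break Shamir's scheme [16]. Our proof treats $\gamma$ and $K$ as constants and gives no useful value of $n_0$. It leaves open whether boxes with sides of density $n^{-c}$ are equidistributed at every constant rate.

## Appendix: Proof of Theorem 2

This proof is included for completeness. The interpolation is the hidden-derivative method of [11], [12], and the power series step follows Kopparty [17]. We write $F^{[j]}$ for the $j$th Hasse derivative.

*Interpolation.* Take a large constant $r$ and then a much larger constant $m$. Put $H_r=\sum_{j\le r}1/j$ and $W=(1+\alpha/8)m(r+1)/H_r$. We seek $Q$ in the span of the monomials $X^uY_0^{e_0}\cdots Y_r^{e_r}$ with
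$$u<\frac{\alpha mN}2,\qquad e_0\le\frac{\alpha m}4,\qquad\sum_{j\ge1}e_j\le\Big(1+\frac\alpha4\Big)m,\qquad\sum_{j\ge1}je_j\le W.$$
Let $\mathcal V$ be the volume of the simplex $\{e\in\mathbb R_{\ge0}^r:\sum je_j\le W\}$. On it, $\sum_{j\ge1}e_j$ has mean $(1+\alpha/8)m$. By Markov's inequality, at least an $\alpha/10$ fraction satisfies the third condition. So there are at least $(1-o(1))\alpha^3m^2N\mathcal V/80$ monomials, where $o(1)$ refers to $m\to\infty$.

For each $i$ and each $y\in L_i$, substitute
$$X=x_i+T,\qquad Y_0=y-\sum_{j=1}^r(-T)^jY_j+E.$$
Require the coefficient of $T^aE^bY_1^{e_1}\cdots Y_r^{e_r}$ to vanish whenever $a+(r+1)b<m$. Only monomials with $\sum je_j\le W+m$ occur in this range. The number of linear conditions is thus at most
$$(1+o(1))\,\ell N\,\frac{m^2}{2(r+1)}\Big(1+\frac mW\Big)^r\mathcal V .$$
Since $(1+m/W)^r\le(3r)^{1/(1+\alpha/8)}$, a nonzero solution $Q$ exists when $r$ is large.

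Let $F$ be one of the polynomials being counted, and put $Y_j=F^{[j]}(x_i+T)$ and $y=F(x_i)$. Taylor's formula shows that $T^{r+1}$ divides $E$. Hence $Q(X,F,\dots,F^{[r]})$ vanishes to order $m$ at every $x_i$. Its degree is less than $mN$, so it is zero.

*Counting.* The total degree of $Q$ in the $Y_j$ is at most $2m<p$. Differentiate $Q$ repeatedly, each time in the highest $Y_j$ present, until a nonzero polynomial in $X$ remains. Each $F$ solves some equation $Q'$ in this chain but not the next one, $\partial Q'/\partial Y_s$. It suffices to count the $F$ belonging to one $Q'$.

Choose $\xi\in\overline{\mathbb F}_p$ at which $(\partial Q'/\partial Y_s)(X,F,\dots,F^{[s]})$ is nonzero for all these $F$. Write $F=\sum_ja_j(X-\xi)^j$, and put $\sigma=(\partial Q'/\partial Y_s)(\xi,a_0,\dots,a_s)$.

For $1\le t<N-s$, the coefficient of $(X-\xi)^t$ in the equation expresses $\binom{s+t}s\sigma a_{s+t}$ as a polynomial of bounded degree in earlier coefficients. In each monomial, the factors $a_{s+t'}$ with $t'\ge1$ satisfy $t'<t$ and $\sum t'\le t$. The binomial coefficient is nonzero because $N\le p$. By induction, $\sigma^{2t-1}a_{s+t}$ is a fixed polynomial of degree $O(t)$ in $a_0,\dots,a_s$.

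Consequently the quantities $\sigma^{2N}(F(x_i)-y)$, for $y\in L_i$, are at most $\ell N$ fixed polynomials of degree $O(N)$ in $s+1\le r+1$ variables. Their pattern of zeros determines $F$. By [18], $q$ polynomials of degree at most $\Delta$ in $v$ variables have at most $\binom{q\Delta+v}{v}$ zero patterns. Here this is $N^{O(1)}$. ∎
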